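\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\R{\mathbb{R}}
\def\lc{{\cal L}}
\def\G{{\cal G}}
\def\de{{\delta}}
\def\ve{{\varepsilon}}
\def\Area{\operatorname{Area}}
\def\Ric{\operatorname{Ric}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assertion}{Assertion}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip \labelsep}
{\hfill$\Box$\par\medskip}

\begin{document}
\title{Stable limit laminations and the area of embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider closed embedded minimal surfaces in a closed Riemannian
three-manifold, with area tending to infinity and genus at most a constant
times the area. We prove that, after division by the area, a subsequence
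converges to a measured minimal lamination which has no singularities and
whose leaves are stable. As a consequence, the Choi--Wang area bound and the
Choi--Schoen compactness theorem hold in every closed three-manifold without
stable measured laminations, in particular in every homogeneous three-sphere.
In these manifolds the area is in fact sublinear in the genus $g$. For
positive Ricci curvature it is $O(g/\log g)$.
\end{abstract}

\section{Introduction.}

This paper describes where the area of a large embedded minimal surface lies.
Let $\Sigma_i$ be closed embedded minimal surfaces in a closed Riemannian
three-manifold $N$, with
\[
\Area(\Sigma_i)\to\infty,\qquad
\mbox{genus}(\Sigma_i)\leq \Lambda \Area(\Sigma_i)
\]
for some constant $\Lambda$. We show in Theorem~\ref{main} that a subsequence
of the varifolds $\Sigma_i/\Area(\Sigma_i)$ converges to a minimal lamination
of all of $N$ with an invariant transverse measure, and that this lamination
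is stable. The curvature, the index and the genus of the $\Sigma_i$ may all be
unbounded, and no assumption is made on the metric of $N$.

Our starting point is the theorem of Meeks, P\'erez and Ros~\cite{mpr1} that
limit leaves of a minimal or constant mean curvature lamination are stable,
which completed a partial result of Meeks and Rosenberg~\cite{mr}. To apply it
to a sequence of surfaces one must first produce a lamination. For bounded
index this was done by Chodosh, Ketover and Maximo~\cite{ckm}. For bounded
genus it is the subject of the theory of Colding and
Minicozzi~\cite{cm4,cm5}. There the limit can be singular, and its
singularities are studied in~\cite{mpr2,mpr3}. These works describe the whole
Hausdorff limit, while we only describe the part which carries the area. In
exchange, the genus may grow and no singularities remain. We do not use
Colding--Minicozzi theory.

The main application is to the problem of bounding area by genus. When $N$ has
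positive Ricci curvature, Choi and Wang~\cite{cw} combined an eigenvalue
estimate with the Yang--Yau inequality to prove that
$\Area(\Sigma)\leq C(g+1)$ for embedded minimal surfaces of genus $g$. Choi
and Schoen~\cite{cs} then proved that the surfaces of a given genus form a
compact set. We extend both theorems to every $N$ without stable measured
laminations, and we show that in such a manifold the linear order of growth is
never attained:
\[
\Area(\Sigma)=o(g)\quad\mbox{as }g\to\infty,
\qquad\mbox{and}\qquad
\Area(\Sigma)\leq C\,\frac{g+2}{\log (g+2)}\quad\mbox{if }\Ric>0 .
\]
See Corollary~\ref{cor2} and Theorem~\ref{thmlog}. To our knowledge, no
sublinear bound was known even in the round three-sphere. The first estimate
and the compactness theorem apply to manifolds of positive scalar curvature
without stable spheres or projective planes, and to all homogeneous
three-spheres. Compactness for fixed genus in a three-sphere with no complete
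stable minimal surface is recorded in the survey~\cite{mp}. For general
homogeneous three-spheres the absence of such surfaces appears there as a
conjecture, which our argument does not need.

Three examples explain the form of Theorem~\ref{main}. In
$\mathbb{S}^2\times\mathbb{S}^1$, rotate a great circle $i$ times about one of
its diameters while moving it once around $\mathbb{S}^1$. The resulting
minimal tori have curvature blowing up along two circles, and the limit is the
foliation by spheres. Thus the transverse measure need not be atomic. Next,
Colding and De Lellis~\cite{cd} constructed surfaces of fixed genus and
unbounded area, in positive scalar curvature, whose Hausdorff limit is a
lamination with two nonremovable singularities on a stable sphere. Thus the
theorem is false for Hausdorff limits, and stable spheres can destroy the area
bound. Finally, the Lawson surfaces $\xi_{m,m}\subset\mathbb{S}^3$
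of~\cite{la} have genus $m^2$ and area of order $m$. Thus the genus cannot be
allowed to grow like the square of the area.

The proof has three steps. In Section~\ref{sec3} we show that the distance to
the next sheet is an approximate positive Jacobi function outside a set whose
capacity is small compared with the area. In Section~\ref{sec4} we take the
limit of the surfaces as seen from a random point. This idea is due to
Benjamini and Schramm~\cite{bs}; for manifolds, and for its relation to the
geodesic flow, see Ab\'ert and Biringer~\cite{ab}. The limit consists of
disjoint stable surfaces, but these could be incomplete, with singularities
dense in $N$. The main step, in Section~\ref{sec5}, is to prove that almost all
of them are complete. It ends with an averaged form of an argument of
Pogorelov~\cite{po}; see also~\cite{cm0}.

\section{The statement of the main theorem.}

Throughout, $N$ is a smooth closed Riemannian three-manifold. For a minimal
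surface in $N$ we write $A$ for the second fundamental form, $K$ for the Gauss
curvature, $K^-=\max\{-K,0\}$, and $V=|A|^2+\Ric(\eta)$, where $\eta$ is a
local unit normal. The symbols $d$, $B_s(x)$, $\nabla$, $\dv$ and $\Delta$ are
intrinsic. Closed surfaces are connected, and their genus is $g=1-\chi/2$.
Positive constants $c,C$ depend only on $N$, and in Sections~\ref{sec4}
and~\ref{sec5} also on $\Lambda$. The Gauss equation gives
\begin{equation}\label{gauss}
\left|2K+|A|^2\right|\leq C,\qquad 2K^-\leq V+C .
\end{equation}

\begin{definition}{\rm
A minimal surface is {\it stable} if $\int Vf^2\leq\int|\nabla f|^2$ for all
compactly supported Lipschitz functions $f$. Equivalently,
$\Delta u+Vu=0$ has a positive solution~\cite{fs}. For a one-sided surface
this says that its two-sided cover is stable.}
\end{definition}

\begin{definition}{\rm
A {\it measured minimal lamination} of $N$ is a pair $(\lc,\mu)$. Here $\lc$ is
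a minimal lamination of $N$ in the sense of~\cite{mpr1}, with bounded second
fundamental form, and $\mu$ is a probability measure with support $\lc$. In
each lamination chart, $\mu$ is required to be the integral of the area
measures of the plaques against a transverse measure. The pair is {\it stable}
if every leaf is stable and
\begin{equation}\label{avg}
\int Vf^2\,d\mu\leq\int|\nabla f|^2\,d\mu
\end{equation}
for every bounded Borel function $f$ that is uniformly Lipschitz along the
leaves.}
\end{definition}

\begin{theorem}\label{main}
Let $\Sigma_i\subset N$ be closed embedded minimal surfaces with areas
$a_i\to\infty$ and genera $g_i\leq\Lambda a_i$. After passing to a
subsequence, there is a stable measured minimal lamination $(\lc,\mu)$ of $N$
such that:
\begin{enumerate}
\item The varifolds $a_i^{-1}\Sigma_i$ converge to the varifold defined by
$\mu$ and the tangent planes of $\lc$.
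\item $a_i^{-1}\Area\{x\in\Sigma_i : |A|(x)\geq C_0\}\to0$, where $C_0$ depends
only on $N$.
\item $\int K\,d\mu\geq-4\pi\liminf g_i/a_i$.
\end{enumerate}
\end{theorem}

We will use the following known facts.
\begin{description}
\item[(F1)] Limit leaves of a minimal lamination are stable in the above sense
(Theorem~1 and Remark~1 of~\cite{mpr1}).
\item[(F2)] If $B_s(x)$ is relatively compact in a stable immersed minimal
surface in $N$ and $s\leq1$, then $|A|(x)\leq C/s$, with $C$ depending only
on $N$ (Schoen~\cite{sc}).
\item[(F3)] Two different germs of minimal surfaces at the same point have
finite order of contact. They meet along arcs through that point, and they are
transverse at the other points of these arcs (see~\cite{cmbook}).
\end{description}

\begin{definition}{\rm
Fix a small $r_0=r_0(N)\in(0,1)$. For a point $x$ of an immersed minimal
surface, the {\it regularity scale} $r(x)$ is the supremum of the $s\leq r_0$
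such that $B_s(x)$ is relatively compact and $|A|\leq1/s$ on $B_s(x)$.}
\end{definition}

The function $r$ is positive and $1$-Lipschitz. Fix a small $\kappa>0$ so that
$B_{100\kappa r(x)}(x)$ is always a graph of slope less than $1/100$ over its
tangent plane at $x$, in normal coordinates. Elliptic theory gives scale
invariant bounds for all derivatives of this graph.

\section{Surfaces of large area are almost stable.}\label{sec3}

We start with a computation in polar coordinates. Its first part is the
classical area estimate of Fiala and Hartman~\cite{ha}.

\begin{lemma}\label{polar}
Let $P$ be a closed discrete subset of a Riemannian surface, not necessarily
complete, and let $d_P=d(\cdot,P)$. For $p\in P$, let $\Omega_p$ be the union
of the geodesic segments from $p$ along which $d_P$ equals arc length. The
sets $\Omega_p$ overlap in zero area, and for $\rho>0$,
\begin{align}
\Area(\Omega_p\cap\{d_P<\rho\})&\leq\pi\rho^2+
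\frac12\int_{\Omega_p}K^-(\rho-d_P)_+^2,\label{p1}\\
\int_{\Omega_p}(\Delta\log d_P)^+&\leq\int_{\Omega_p}K^- .\label{p2}
\end{align}
In (\ref{p2}) the Laplacian is the pointwise one, computed in polar
coordinates about $p$.
\end{lemma}

\begin{proof}
The Lipschitz function $d_P$ is not differentiable at a point which lies in
two of the sets, so the overlaps have zero area. Up to a null set, $\Omega_p$
is given in polar coordinates by $0<t<\ell(\theta)$, with area element
$J\,dt\,d\theta$, where $J''=-KJ$, $J(0)=0$ and $J'(0)=1$. Hence
\[
J(t)\leq t+\int_0^t(t-\tau)K^-J\,d\tau,\qquad
J\,\Delta\log t=\frac{tJ'-J}{t^2}\leq\frac1{t^2}\int_0^t\tau K^-J\,d\tau .
\]
Integrate in $t$ and $\theta$ and exchange the order of integration.
\end{proof}

In the rest of this section $\Sigma\subset N$ is a closed embedded minimal
surface of genus $g$ and area $a$, where $a$ is larger than a constant
depending on $N$. By (\ref{gauss}) and the Gauss--Bonnet formula,
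\begin{equation}\label{E}
E:=\int_\Sigma(1+|A|^2)\leq C(a+g).
\end{equation}

\begin{assertion}\label{as1}
$\Area\{r<s\}\leq Cs^2E$ for all $s>0$.
\end{assertion}

\begin{proof}
We may assume $s\leq r_0$. Let $P$ be a maximal $2s$-separated subset of
$\{|A|>1/s\}$. For $p\in P$, let $y$ maximize $(s-d(p,\cdot))|A|$ on $B_s(p)$,
and put $b=|A|(y)$. Then $B_{1/(2b)}(y)\subset B_s(p)$, and $|A|\leq2b$ on
this ball. So $|\nabla A|\leq Cb^2$ on $B_{1/(4b)}(y)$, and
$\int_{B_s(p)}|A|^2\geq c$, as in~\cite{cs}. Therefore $\#P\leq CE$. Since
$\{r<s\}\subset\{d_P<3s\}$, we conclude by summing (\ref{p1}) over $P$.
\end{proof}

Let $\widehat\Sigma$ be the double cover of $\Sigma$ formed by its unit normal
vectors. For $x\in\widehat\Sigma$, let $w(x)\in(0,\infty]$ be the first
positive time at which the geodesic of $N$ with initial vector $x$ meets
$\Sigma$. Put $\ve=a^{-1/2}$. Define $q(x)$ as the supremum of the
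$t\leq\kappa r(x)$ such that
\[
\mbox{$w$ is smooth, \ $w\leq\ve$ \ and \ $|\nabla w|\leq1$ \ on }
B_t(x)\subset\widehat\Sigma ,
\]
with $q(x)=0$ if there is no such $t>0$. The function $q$ is $1$-Lipschitz.

\begin{assertion}\label{as2}
$\Area\{q<s\}\leq Cs^2E$ for all $s\geq a^{-1/4}$.
\end{assertion}

\begin{proof}
Put $S=s/\kappa$. We may assume $S\leq r_0$. We have $\ve\leq s$ and
$1/\ve\leq s^2E$, so by Assertion~\ref{as1} it is enough to prove
\begin{equation}\label{count}
\Area\{q<s,\ r\geq S\}\leq C\Area\{r<S\}+C/\ve .
\end{equation}
Let $D_t\subset\R^2$ be the disk of radius $t$. A {\it box} is a cylinder
$Q=D_{10s}\times(-10s,10s)$ in normal coordinates of $N$. Its {\it core} is the
set of unit vectors based within distance $s$ of its center and making an angle
less than $1/100$ with the upward direction. Choose at most $Cs^{-3}$ boxes,
with overlap at most $C$, whose cores cover the unit tangent bundle of $N$.

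Fix a box $Q$. Consider the components of $\Sigma\cap Q$ which are graphs of
slope at most one over all of $D_{10s}$, and let $u_1<\dots<u_n$ be their
graphing functions. Every $x\in\widehat\Sigma$ in the core with $r(x)\geq S$ is
the upward normal to one of these graphs. We then call its index $j$
{\it central}. In this case $|\nabla u_j|<1/20$ and $|u_j|<2s$. For a small
constant $c_1$, consider the conditions:
\begin{enumerate}
\item[(a)] $j<n$ and $u_{j+1}-u_j\leq c_1\ve$ on $D_{8s}$.
\item[(b)] No point of $\Sigma$ over $D_{6s}$ lies strictly between the graphs
of $u_j$ and $u_{j+1}$.
\end{enumerate}
The positive function $u_{j+1}-u_j$ solves a linear, uniformly elliptic
equation on $D_{9s}$, with scale invariant bounds on the coefficients. If a
central $j$ satisfies (a) and (b), then this function has small gradient on
$D_{6s}$. For $x$ as above, the normal geodesics from $B_s(x)$ then first meet
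$\Sigma$ in the graph of $u_{j+1}$, almost orthogonally and within distance
$\ve$. Thus $q(x)\geq s$.

Since $\sum_j(u_{j+1}-u_j)(0)\leq20s$, the Harnack inequality shows that (a)
fails for at most $Cs/\ve$ indices. Suppose that a central $j$ satisfies (a)
but not (b). Some component of $\Sigma\cap Q$ is then trapped between the two
graphs and has a point over $D_{6s}$. By the monotonicity formula, its part
over $D_{7s}$ has area at least $cs^2$. We claim that $r<S$ on this part.
Otherwise it contains the center $y$ of an almost flat disk of radius $100s$.
As $B_{s/2}(y)$ stays within $c_1s$ of the graph of $u_j$, this disk has slope
less than $1/5$ in $Q$. The component is then a graph over $D_{10s}$ between
$u_j$ and $u_{j+1}$, which is impossible. This proves the claim.

The regions between consecutive graphs are disjoint. So the number of central
indices for which (a) or (b) fails is at most
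$Cs/\ve+Cs^{-2}\Area(Q\cap\{r<S\})$. Each graph has area at most $Cs^2$, and
summing over the boxes gives (\ref{count}).
\end{proof}

For $0<s\leq1/2$ let $\zeta_s(t)$ be $0$ for $t\leq s^2$, be $1$ for $t\geq s$,
and be $\log(t/s^2)/|\log s|$ in between.

\begin{assertion}\label{as3}
Let $a^{-1/16}\leq s\leq1/2$ and $\zeta=\zeta_s\circ q$. If $f$ is Lipschitz
near the support of $\zeta$, then
\[
\int_{\widehat\Sigma}|\nabla\zeta|^2\leq\frac{CE}{|\log s|},\qquad
\int_{\widehat\Sigma}(V-Ca^{-1/8})\,\zeta^2f^2\leq
\int_{\widehat\Sigma}|\nabla(\zeta f)|^2 .
\]
\end{assertion}

\begin{proof}
By Assertion~\ref{as2}, each dyadic range of values of $q$ in $[s^2,s]$
contributes at most $CE$ to $\int q^{-2}$. This gives the first inequality.

Suppose $t=q(x)\geq s^2\geq a^{-1/8}$. The normal graph of $w$ over $B_t(x)$
lies in $\Sigma$, so $w$ and $0$ both solve the minimal graph equation there.
The Harnack inequality and interior estimates give
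$t|\nabla w|+t^2|\nabla^2w|\leq Cw$ at $x$. The linear part of the equation is
$\Delta w+Vw$ and the remainder is quadratic. Hence at $x$,
\[
|\Delta w+Vw|\leq Ct^{-3}w^2\leq Ca^{-1/8}w .
\]
Now apply $\int|\nabla\phi|^2\geq-\int\phi^2\,\Delta w/w$ to $\phi=\zeta f$.
\end{proof}

\section{The limit measure.}\label{sec4}

Let $\G$ be the set of all germs of unoriented embedded minimal surfaces in
$N$. Every minimal surface maps to $\G$, and these maps make $\G$ a Riemannian
surface with uncountably many components. It is Hausdorff by (F3). We call its
components {\it leaves}, and denote by $L_x$ the leaf through $x$. The base
point map immerses $L_x$ in $N$ as the largest minimal continuation of the germ
$x$. A leaf need not be complete. The function $r$ is defined on $\G$, and we
put $\G_s=\{r\geq s\}$.

We also give $\G$ the coarser topology of convergence of infinite jets, which
is separable and metrizable by (F3). Limits of germs, continuity on $\G$ and
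Borel sets refer to this topology. By the compactness of pointed minimal
immersions with bounded curvature, each $\G_s$ is compact, and convergence in
$\G_s$ is the same as smooth convergence of the disks $B_{50\kappa s}(x)$.
Using chains of such disks, one sees that the intrinsic distance and integrals
of Borel functions along leaves are Borel. So are infima of leafwise continuous
weighted lengths of paths, since they are essential infima over broken
geodesics. This accounts for the measurability of the objects used below.

Let $\Sigma_i$ be as in Theorem~\ref{main}. Each $\Sigma_i$ is a leaf, and
$E\leq Ca_i$ by (\ref{E}). Let $\widehat\mu_i$ be the image of the normalized
area of $\widehat\Sigma_i$ under $x\mapsto(\mbox{germ at }x,\ q(x))$. It is a
probability measure on the closed set
\[
{\cal W}=\{(x,t)\in\G\times[0,1] : t\leq\kappa r(x)\}.
\]
These measures are tight by Assertion~\ref{as1}. We pass to a subsequence
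converging weakly to a probability measure $\widehat\mu$, and let $\mu_i$,
$\mu$ be the projections to $\G$. By Assertions~\ref{as1} and~\ref{as2} and
lower semicontinuity,
\begin{equation}\label{weak}
\mu\{r<s\}\leq Cs^2,\qquad\widehat\mu\{t<s\}\leq Cs^2,\qquad
\int|A|^2\,d\mu\leq C .
\end{equation}
Below, $dx$ and $dy$ denote area on a leaf.

\begin{assertion}\label{as4}
The measure $\lambda$ on unit tangent vectors to the leaves, given by $\mu$
and uniform angle, is invariant under the geodesic flow. For every Borel
function $F\geq0$,
\begin{equation}\label{mtp}
\int\!\!\int_{L_x}F(x,y)\,dy\,d\mu(x)=\int\!\!\int_{L_y}F(x,y)\,dx\,d\mu(y).
\end{equation}
\end{assertion}

\begin{proof}
Let $\phi_T$ be the geodesic flow. The normalized Liouville measures
$\lambda_i$ of the $\Sigma_i$ are invariant and converge to $\lambda$. Fix
$T>0$. The set $U_s$ of vectors whose geodesic exists and stays in $\G_s$
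during $[0,T]$ is compact, and $\phi_T$ is continuous on it. A geodesic of
$\Sigma_i$ that starts outside $U_s$ spends time at least $s$ in $\{r<2s\}$
during $[0,T+s]$. Hence $\lambda_i(U_s)\geq1-C(T+s)s$. A subsequential limit of
the joint distributions of $(v,\phi_Tv)$ has both marginals equal to $\lambda$,
and it gives mass at least $1-C(T+s)s$ to the graph of $\phi_T$ over $U_s$.
Letting $s\to0$, we see that $\phi_T$ is defined almost everywhere and
preserves $\lambda$.

Call $x,y$ {\it close} if $d(x,y)<\kappa\min\{r(x),r(y)\}$. For $F$ supported
on close pairs, (\ref{mtp}) follows in polar coordinates from the invariance of
$\lambda$ and the symmetry $J(v,t)=J(-\phi_tv,t)$ of the area element. In
general, integrate over chains $x=x_0,\dots,x_n=y$ in which consecutive points
are close. By the case just proved, we can move $d\mu$ from $x_0$ to $x_n$ one
step at a time. This gives (\ref{mtp}) for $Fv_n$, where $v_n(x,y)<\infty$ is
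the volume of the set of chains from $x$ to $y$. Every pair of points in a
leaf has $v_n>0$ for some $n$, and so (\ref{mtp}) holds for all $F$.
\end{proof}

We record three consequences of (\ref{mtp}). First, a Borel set is $\mu$-null
if and only if it meets $L_x$ in zero area for $\mu$-almost every $x$.

Second, let $k(x,y)$ be $(\kappa r(y)-d(x,y))_+$ divided by its integral in
$x$, so that $\int k(x,y)\,dx=1$. If $\beta$ is a Borel family of nonnegative
Radon measures on the leaves, define its {\it mean} by
$\overline\beta(B)=\int\!\int_{B\cap L_x}k(x,y)\,d\beta(y)\,d\mu(x)$. The mean
of area is $\mu$. Applying (\ref{mtp}) to
$(x,x')\mapsto\int F(x,y)k(x',y)\,d\beta(y)$, we get
\begin{equation}\label{mean}
\int\!\!\int_{L_x}F(x,y)\,d\beta(y)\,d\mu(x)=
\int\!\!\int_{L_y}F(x,y)\,dx\,d\overline\beta(y).
\end{equation}

Third, let $Y$ be a bounded Borel vector field tangent to the leaves and
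vanishing outside some $\G_s$. Then
\begin{equation}\label{div}
\dv Y\leq\beta_1-\beta_2\ \mbox{ on almost every leaf}
\quad\Longrightarrow\quad
\overline{\beta_2}(\G)\leq\overline{\beta_1}(\G).
\end{equation}
To see this, test the inequality against $k(x,\cdot)$ and integrate with
respect to $d\mu(x)$. The term containing $Y$ vanishes by (\ref{mtp}), because
$\int\nabla_yk(x,y)\,dx=0$.

\begin{assertion}\label{as5}
Inequality (\ref{avg}) holds for every bounded Borel function $f$ on $\G$ that
is uniformly Lipschitz along the leaves.
\end{assertion}

\begin{proof}
Fix $s$ small, $\theta>0$ and $0<\tau<s^2$. Let $M_\tau$ be the operator that
averages over $B_\tau(x)$ with a smooth radial weight of compact support. Let
$\varphi$ be continuous on $\G$, with $|\varphi|\leq m:=\sup|f|$. Then
$h=M_\tau\varphi$ and $|\nabla h|$ are continuous on the compact set
$\G_{s^2/\kappa}$. So $V\zeta_s(t)^2h^2$ and $\zeta_s(t)^2|\nabla h|^2$ are
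bounded and continuous on ${\cal W}$. Applying Assertion~\ref{as3} to $h$ and
letting $i\to\infty$, we obtain
\[
\int V\zeta_s^2h^2\,d\widehat\mu\leq(1+\theta)\int\zeta_s^2|\nabla h|^2\,
d\widehat\mu+\frac{C(1+\theta^{-1})m^2}{|\log s|}.
\]
Let $\varphi\to f$ in $L^2(\mu)$. By (\ref{mtp}), $M_\tau\varphi$ and its
gradient converge in $L^2(\G_{s^2/\kappa},\mu)$, so the inequality holds for
$h=M_\tau f$. As $\tau\to0$, this function and its gradient converge boundedly
to $f$ and $\nabla f$, almost everywhere on each leaf and hence $\mu$-almost
everywhere. Finally let $s\to0$, using (\ref{weak}), and then $\theta\to0$.
\end{proof}

\begin{assertion}\label{as6}
There is a Borel union of leaves $X$ with $\mu(X)=1$, such that the base point
map $X\to N$ is injective and every leaf in $X$ is stable.
\end{assertion}

\begin{proof}
Here $s$ ranges over small powers of $1/2$. After passing to a subsequence,
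$\Sigma_i\cap\G_s$ converges in the Hausdorff sense to a compact set
$Z_s\subset\G_s$ for each $s$, and $\mu(Z_s)\geq1-Cs^2$. Let
$Z=\bigcup_s Z_s$. Two germs in $Z$ with the same base point are equal.
Otherwise, by (F3), the approximating disks in $\Sigma_i$ would cross.

If $x\in Z_s$, then $B_{\kappa s}(x)\subset Z$. So the ball of radius
$\kappa s$ about a point outside $Z$ misses $Z_s$. By (\ref{mtp}) and Fatou's
lemma,
\[
\liminf_{s\to0}s^{-2}\Area\left(B_{\kappa r(x)}(x)-Z_s\right)<\infty
\]
for almost every $x$, and for such $x$ the set $B_{\kappa r(x)}(x)-Z$ is
finite. Let $X$ be the union of the leaves in which almost every point
satisfies the displayed condition. Then $\mu(X)=1$, and each leaf in $X$ has
only countably many points outside $Z$. Two different germs in $X$ with the
same base point would meet along an arc, and at some point of this arc both
germs would belong to $Z$. Hence $X\to N$ is injective.

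Only countably many leaves in $X$ are unstable. If not, choose in each
unstable leaf a smooth compact domain with negative first Dirichlet
eigenvalue. The space of smooth embeddings of compact surfaces in $N$ is
separable and metrizable, so one of these domains, $\Omega$, is a smooth limit
of others. Over a slightly smaller unstable domain $\Omega'$, these are graphs
of nowhere zero normal sections $u_n\to0$. Fix $p\in\Omega'$. By the Harnack
inequality, $|u_n|/|u_n(p)|$ subconverges to a positive solution of
$\Delta u+Vu=0$ on $\Omega'$, which is a contradiction.

If a leaf has positive measure, then by (\ref{mtp}) the restriction of $\mu$
to it is a multiple of area, and it is stable by Assertion~\ref{as5}. So the
unstable leaves in $X$ form a null set, which we remove.
\end{proof}

\section{Removing the singularities.}\label{sec5}

For $x\in X$, let $\de(x)\in(0,\infty]$ be the infimum of the lengths of the
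divergent paths in $L_x$ that start at $x$. Our goal is to show that
$\de=\infty$ almost everywhere.

Balls $B_s(x)$ with $s<\de(x)$ are relatively compact. On an incomplete leaf,
$\de$ is $1$-Lipschitz and $\de-s$ is the distance to $\{\de=s\}$ wherever
$\de>s$. In particular, $\de$ decreases with unit speed along some geodesic
from each point, and $|\nabla\de|=1$ almost everywhere. Put
$\de_1=\min\{\de,1\}$. By (F2) and (\ref{weak}),
\begin{equation}\label{rdelta}
c\,\de_1\leq r\leq\de_1\ \mbox{ on }X,\qquad\mu\{\de<s\}\leq Cs^2 .
\end{equation}
We will also use the complete metric $ds^*=ds/\de_1$ on the leaves, with
distance $d^*$ and balls $B^*_R$. The function $\log\de_1$ is $1$-Lipschitz
for this metric. By (\ref{rdelta}), its balls of a fixed small radius are
uniformly bi-Lipschitz to Euclidean disks. So the area of $B^*_R$ in this
metric is bounded in terms of $R$.

\begin{assertion}\label{as7}
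For $0<s<\rho<1/10$,
\begin{equation}\label{area}
\mu\{s<\de<\rho\}\leq C\rho^2\,\frac{\mu\{\de<3s\}}{s^2}
+\frac12\int K^-(\rho+2s-\de)_+^2\,d\mu .
\end{equation}
Moreover, on almost every leaf the distribution $\Delta\log\de$ is a Radon
measure in $\{\de<1\}$, and the restriction $\beta$ of
$|A|^2dx+|\Delta\log\de|$ to $\{\de<1\}$ satisfies
$\overline\beta(\G)<\infty$.
\end{assertion}

\begin{proof}
Fix a small constant $c_2$ and a maximal $c_2s$-separated subset of $N$. Let
$P$ be the set of $p\in X$ with $s/2<\de(p)<2s$ at which the ambient distance
to some point of this subset has a leafwise local minimum, of value at most
$c_2s$. By (\ref{rdelta}), the leaves are almost flat at scale $c_2s$ near
these points. So $P$ is a Borel set, each intrinsic ball of radius $c_2s$
contains at most $C$ of its points, and every point of $\{\de=s\}$ is within
distance $s/2$ of $P$. By (\ref{mean}), the mean of counting measure on $P$ has
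total mass at most $Cs^{-2}\mu\{\de<3s\}$.

On an incomplete leaf, $d_P\geq\de-2s$ everywhere, and $d_P\leq\de-s/2$ where
$\de>s$. Hence every point with $s<\de<\infty$ is joined to $P$ by a shortest
geodesic, and so lies in some $\Omega_p$. Integrate (\ref{p1}) and (\ref{p2})
against the mean of counting measure and use (\ref{mean}). This gives
(\ref{area}) and
\[
\int_{\{2s<\de<\infty\}}(\Delta\log d_P)^+\,d\mu\leq\int K^-\,d\mu\leq C .
\]
In $\{2s<\de<\infty\}$ the distance function $d_P$ is locally semiconcave. So
the distributional Laplacian of $\log d_P$ is a measure there, with
nonpositive singular part.

Now take $4s<\rho$. Let $\xi$ be the piecewise linear function of $\de$ which
equals $1$ on $[2\rho,1]$ and vanishes outside $[\rho,2]$. By (\ref{rdelta}),
$\int|\nabla\xi|\,d_P^{-1}\,d\mu\leq C$. Applying (\ref{div}) to
$Y=\xi\nabla\log d_P$, we find that the mean of the measure
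$\xi|\Delta\log d_P|$ has mass at most $C$, independently of $s$ and $\rho$. As
$s\to0$, $\log d_P\to\log\de$ locally uniformly. Lower semicontinuity of total
variation and Fatou's lemma give the same bound for $\xi|\Delta\log\de|$. To
finish, let $\rho\to0$ and use (\ref{weak}).
\end{proof}

Remove from $X$ the null set of leaves on which $\beta$ is not locally finite,
and define
\[
F(x)=\int_{L_x}(22-d^*(x,y))_+\,d\beta(y).
\]
This function is continuous along the leaves, and (\ref{mean}) gives
\begin{equation}\label{F}
\int F\de_1^{-2}\,d\mu\leq C\,\overline\beta(\G)<\infty .
\end{equation}
Define the {\it cost} of a path $\gamma$ from $x$ to $y$ in a leaf as
\[
\int_\gamma(1+F)\,ds^*-\log\de_1(x)+\log\de_1(y).
\]
The cost is nonnegative and additive. For $s<\de(x)<1$, let $G_s(x)$ be the
infimum of the costs of paths from $x$ to $\{\de=s\}$. Put $G_s=0$ on
$\{\de\leq s\}$. Then $G_s$ is locally Lipschitz along the leaves, and it does
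not decrease as $s$ decreases. Where $s<\de<1$ we have
$|\nabla(G_s+\log\de)|\leq(1+F)/\de$. Therefore
\begin{equation}\label{G}
\langle\nabla G_s,\nabla\log\de\rangle\leq F\de^{-2}
\quad\mbox{almost everywhere in }\{\de<1\}.
\end{equation}

The next assertion is the geometric part of the argument. A path of finite
cost could only end at an isolated singularity around which the leaf is
almost flat. Embeddedness prevents the leaf from spiraling there, and so the
singularity would be removable.

\begin{assertion}\label{as8}
If $x\in X$ and $\de(x)<1$, then $G_s(x)\to\infty$ as $s\to0$.
\end{assertion}

\begin{proof}
Suppose not, and write $L=L_x$. Take paths of bounded cost from $x$ to
$\{\de=s\}$, with unit speed for $ds^*$, and let $s\to0$. A subsequence
converges to a path $\gamma\colon[0,\infty)\to L$ which is $1$-Lipschitz for
$d^*$ and for which
\[
t+\log\de_1(\gamma(t))+\int_0^tF(\gamma(t'))\,dt'
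\]
is bounded above. Since $t+\log\de_1(\gamma(t))$ is nondecreasing, the product
$e^t\de(\gamma(t))$ has a finite positive limit, and
$\int_0^\infty F(\gamma(t))\,dt<\infty$. We have
$F(\gamma(t'))\geq\beta(B^*_{20}(\gamma(t)))$ for $|t-t'|\leq1$. Hence
\begin{equation}\label{small}
\beta(B^*_{20}(\gamma(t)))\to0\quad\mbox{as }t\to\infty .
\end{equation}

{\it Step 1: the shape of $L$ near $\gamma(t)$.} Given $t_n\to\infty$, rescale
$N$ about $\gamma(t_n)$ by the factor $1/\de(\gamma(t_n))$. By
(\ref{rdelta}), a subsequence of the pointed leaves converges smoothly, on sets
of bounded $d^*$-radius, to a minimal immersion
$\psi\colon(L_\infty,x_\infty)\to\R^3$. The rescaled functions $\de$ converge
locally uniformly to a positive function $\de_\infty$, and
$ds^*=ds/\de_\infty$ is complete.

The measure $\beta$ is scale invariant. So (\ref{small}) shows that $\psi$ maps
$U=B^*_{20}(x_\infty)$ into a plane, which we identify with $\mathbb{C}$, and
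that $\log\de_\infty$ is harmonic on $U$. Also $|\nabla\de_\infty|=1$ on $U$,
because the geodesics of unit descent pass to the limit. Locally, then,
$\de_\infty=|h\circ\psi|$ with $h$ holomorphic and $|h'|=1$. Thus $h$ is an
isometry, and $\de_\infty=|\psi-z_0|$ on $U$ for a fixed $z_0\in\mathbb{C}$.
So $ds^*$ is flat on $U$. After a rotation, its exponential map at $x_\infty$
followed by $\psi$ is $z\mapsto z_0+e^z$, for $|z|<20$.

The sequence $t_n$ was arbitrary. So for all large $t$ there is an immersion
$\Phi_t\colon\{|z|<19\}\to L$ with $\Phi_t(0)=\gamma(t)$ which, in suitable
rescaled normal coordinates of $N$, converges smoothly to $z\mapsto e^z-1$ as
$t\to\infty$. Moreover $\Phi_t^*ds^*\to|dz|$ uniformly. We choose the $\Phi_t$
compatible with an orientation transported along $\gamma$.

{\it Step 2: the leaf closes up after one turn.} For $|z|\leq11$, the normal
geodesic at $\Phi_t(z)$ meets the next turn of the surface at a point
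$\Phi_t(z')$ with $z'$ near $z+2\pi i$. Let $w_t(z)$ be the signed distance to
this point. After rescaling, $w_t$ tends smoothly to zero. If $w_t(z)=0$, then
$\Phi_t(z)=\Phi_t(z')$ in $L$, since $L\to N$ is injective, and so $w_t$
vanishes near $z$. Hence $w_t$ is either identically zero or nowhere zero. In
the second case, the Harnack inequality shows that $w_t/w_t(0)$ subconverges to
a positive harmonic function on $\{|z|<11\}$. The logarithm of such a function
has gradient at most $2/11$ at the origin.

Put $\omega(t)=|w_t(0)|$. The next turn is obtained by continuing $L$ once
around the center in the positive direction, so it does not depend on the
choice of $\Phi_t$. Thus for $t'$ near $t$, $\omega(t')$ is the value of
$|w_t|$ at the point near $0$ that represents $\gamma(t')$. It follows that for
large $t$ either $\omega\equiv0$, or $\omega>0$ and $(\log\omega)'\geq-1/2$
almost everywhere. The second possibility gives
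$\liminf e^{t/2}\omega(t)>0$, whereas
$\omega(t)\leq\de(\gamma(t))=O(e^{-t})$. So $w_t\equiv0$ for large $t$.
Consequently $\gamma(t)$ lies on the middle circle of an annulus
${\cal A}_t\subset L$ which, after rescaling, converges smoothly and with
multiplicity one to a flat round annulus of radii $e^{-5}$ and $e^5$.

{\it Step 3: the singularity is removable.} Let $p_t\in N$ be the point
corresponding to the center of this round annulus. For $|t-t'|\leq1$ the
annulus ${\cal A}_t$ contains the middle circle of ${\cal A}_{t'}$. On the
overlap, $\de$ agrees up to $o(e^{-t})$ with the ambient distance to either
center. Hence $\dist_N(p_t,p_{t'})=o(e^{-t})$. Summing, $p_t$ converges to a
point $p\in N$ and $\dist_N(p_t,p)=o(e^{-t})$.

Let $\varrho=\dist_N(\cdot,p)$. Then $|\nabla\varrho|\to1$ on ${\cal A}_t$, and
the level curve of $\varrho$ in ${\cal A}_t$ through $\gamma(t)$ is an almost
round circle. Since $e^t\varrho(\gamma(t))$ has a positive limit, two large
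times with the same value of $\varrho$ are close to each other and give the
same circle. These circles therefore sweep out a punctured disk $D\subset L$,
properly embedded in a punctured ball about $p$, with
\[
\Area(D\cap\{\varrho<s\})=(\pi+o(1))s^2 .
\]
A cutoff at $p$ shows that $D\cup\{p\}$ is a stationary integral varifold in
the ball. Its density at $p$ is one, so it is a smooth minimal surface by
Allard's theorem~\cite{al}. By the definition of a leaf, its germ at $p$
belongs to $L$. Then $\gamma(t)$ converges in $L$, which contradicts
$\de(\gamma(t))\to0$.
\end{proof}

\begin{assertion}\label{as9}
Almost every leaf is complete.
\end{assertion}

\begin{proof}
Let $s<\rho<1/10$. Let $\chi$ be $1$ on $\{\de\leq\rho\}$, be $0$ on
$\{\de\geq e\rho\}$, and be $\log(e\rho/\de)$ in between. Apply (\ref{div}) to
$Y=\chi\min\{G_s,1\}\nabla\log\de$. Using (\ref{G}) we get
\[
\int_{\{\rho<\de<e\rho\}}\frac{\min\{G_s,1\}}{\de^2}\,d\mu\leq
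\overline\beta\{\de\leq e\rho\}+\int_{\{\de\leq e\rho\}}\frac F{\de^2}\,d\mu .
\]
As $s\to0$, the numerator on the left tends to $1$ by Assertion~\ref{as8}. The
right-hand side tends to zero with $\rho$, by Assertion~\ref{as7} and
(\ref{F}). Summing over overlapping ranges of scales, we improve
(\ref{rdelta}) to
\[
\mu\{\de<\rho\}=o(\rho^2).
\]
So the first term on the right of (\ref{area}) disappears as $s\to0$. With
$f=(\rho-\de)_+$, inequalities (\ref{area}) and (\ref{gauss}) and
Assertion~\ref{as5} now give
\[
4\mu\{\de<\rho\}\leq\int2K^-f^2\,d\mu\leq\int(|\nabla f|^2+Cf^2)\,d\mu
\leq(1+C\rho^2)\,\mu\{\de<\rho\}.
\]
Therefore $\mu\{\de<\rho\}=0$ for small $\rho$. Every incomplete leaf meets
this set in positive area, so the incomplete leaves form a null set.
\end{proof}

\smallskip\noindent{\it Proof of Theorem~\ref{main}.}
Remove the incomplete leaves from $X$. By (F2), $X\subset\G_c$ for some $c$
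depending only on $N$. So the closure $\overline X$ in $\G$ is compact, and the
geodesic flow over it is continuous and defined for all time. By
Assertion~\ref{as4}, the support of $\mu$ is a compact union of complete
leaves. Transverse intersections persist under perturbation, so (F3) and
Assertion~\ref{as6} imply that the base point map is injective on
$\overline X$. We may thus identify the support of $\mu$ with a compact set
$\lc\subset N$. Locally $\lc$ is a closed family of disjoint minimal graphs of
bounded curvature, and so it is a minimal lamination.

By (\ref{mtp}), the integral of a function over a lamination chart does not
change when the function is replaced by its averages over the plaques. This
says that $(\lc,\mu)$ is a measured lamination. Limit leaves of $\lc$ are
stable by (F1). Any other leaf contains a nonempty open subset of $\lc$, so it
has positive measure, lies in $X$ and is stable. Inequality (\ref{avg}) is
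Assertion~\ref{as5}.

Finally, the tangent plane, $|A|$ and $K$ are continuous on $\G$, and
$\mu_i\to\mu$ weakly. This gives item~1, and also item~2 with $C_0=2/c$. Since
$K$ is bounded above,
\[
\int K\,d\mu\geq\limsup\int K\,d\mu_i=\limsup\frac{4\pi(1-g_i)}{a_i},
\]
which is item~3.\hfill$\Box$

\section{Area bounds and compactness.}

In this section $\Sigma\subset N$ is any closed embedded minimal surface, and
$g$ is its genus.

\begin{corollary}\label{cor1}
Suppose that every stable measured minimal lamination of $N$ has
$\int K\,d\mu<0$. Then $\Area(\Sigma)+\mbox{\rm Index}(\Sigma)\leq C(g+1)$.
\end{corollary}

\begin{proof}
If the area bound fails, there is a sequence with $(g_i+1)/a_i\to0$, and
item~3 of Theorem~\ref{main} gives a contradiction. The index bound follows
from the inequality $\mbox{Index}(\Sigma)\leq C(\Area(\Sigma)+g+1)$ of Ejiri
and Micallef~\cite{em}, applied to the orientable cover if necessary.
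\end{proof}

\begin{corollary}\label{cor2}
Suppose that $N$ has no stable measured minimal lamination. Then:
\begin{enumerate}
\item For every $\epsilon>0$ there is a constant $C_\epsilon$ such that
$\Area(\Sigma)\leq\epsilon g+C_\epsilon$ for all $\Sigma$.
\item For every $g_0$, the set of closed embedded minimal surfaces of genus at
most $g_0$ is compact in the smooth topology.
\end{enumerate}
The hypothesis holds in each of the following cases:
\begin{enumerate}
\item[(a)] $N$ has positive Ricci curvature.
\item[(b)] $N$ has positive scalar curvature and contains no stable embedded
minimal sphere or projective plane.
\item[(c)] $N$ is a homogeneous three-sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
A sequence violating item~1 has $a_i\to\infty$ and $g_i\leq a_i/\epsilon$,
which Theorem~\ref{main} excludes. In particular, surfaces of bounded genus
have bounded area. A sequence with bounded area and genus subconverges, with
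finite multiplicity, to a closed embedded minimal surface. The convergence is
smooth if the multiplicity is one, and otherwise the limit is stable;
see~\cite{cs,wh}. A closed stable surface with its normalized area is a stable
measured lamination. This proves item~2.

In case (a), inequality (\ref{avg}) fails for $f=1$. In case (b), a complete
two-sided stable minimal surface is compact and is a sphere~\cite{fs,gl}. So
any leaf would be a stable sphere or projective plane.

In case (c), $N$ is $SU(2)$ with a left invariant metric. Suppose that
$(\lc,\mu)$ is stable. A right invariant vector field $Y$ is a Killing field,
so $\langle Y,\eta\rangle$ is locally a Jacobi function. Let
$f=|\langle Y,\eta\rangle|$. Then $\dv(f\nabla f)=|\nabla f|^2-Vf^2$, and by
the divergence theorem $f$ gives equality in (\ref{avg}). Applying (\ref{avg})
to $f+t$ for small $t\in\R$, we get $\int Vf\,d\mu=0$. On each leaf,
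$\Delta f+Vf$ is a nonnegative measure, and its mean has total mass
$\int Vf\,d\mu=0$. So on almost every leaf $f$ solves $\Delta f+Vf=0$, and it
is either positive or identically zero.

Choose a leaf $L$ on which this holds for a countable dense set of fields $Y$,
and a small disk $D\subset L$ centered at a point $x$. By density, no function
$\langle Y,\eta\rangle$ changes sign on $D$. By the maximum principle, every
right invariant field tangent to $D$ at $x$ is tangent to all of $D$. These
fields then form a two-dimensional subalgebra of $\mathfrak{su}(2)$, and no
such subalgebra exists.
\end{proof}

In case (a), Section~\ref{sec3} already gives a rate.

\begin{theorem}\label{thmlog}
If $N$ has positive Ricci curvature, then
$\Area(\Sigma)\leq C(g+2)/\log(g+2)$.
\end{theorem}

\begin{proof}
We may assume that $a=\Area(\Sigma)$ is large. Take $s=a^{-1/16}$ and $f=1$ in
Assertion~\ref{as3}. Since $V\geq c$, we get $\int\zeta^2\leq CE/\log a$. By
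Assertion~\ref{as2}, $\int\zeta^2\geq2a-Ca^{-1/8}E$. Together with (\ref{E}),
this gives $a\log a\leq C(a+g)$, and hence $a\log a\leq Cg$. The theorem
follows by considering separately the cases $a\geq\sqrt{g+2}$ and
$a<\sqrt{g+2}$.
\end{proof}

\begin{remark}{\rm
If $N$ has positive scalar curvature and does contain stable spheres,
Theorem~\ref{main} shows that the area of any sequence with $a_i\to\infty$ and
$g_i=O(a_i)$ concentrates on a disjoint family of stable spheres and
projective planes. In this sense the behavior of the examples in~\cite{cd} is
the only way in which the linear area bound can fail.}
\end{remark}

\begin{remark}{\rm
We have not determined the optimal growth of the area. In the round
three-sphere, the largest area in genus at most $g$ lies between $c\sqrt g$,
given by the Lawson surfaces, and $Cg/\log g$, for large $g$. It is natural to
ask whether the lower order is the true one, and whether item~1 of
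Theorem~\ref{main} holds whenever $g_i=o(a_i^2)$.}
\end{remark}

\end{document}
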